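\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bnd}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\fp}{\mathsf{fp}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MSO}{\mathsf{MSO}_2}
\newcommand{\CMSO}{\mathsf{CMSO}_2}
\newcommand{\Bundle}{\mathsf{Bundle}}
\newcommand{\Cluster}{\mathsf{Cluster}}
\newcommand{\co}[1]{\overline{#1}}

\title{Isomorphism of Structures With Bounded Treewidth\\ in Subpolynomial Update Time and in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a graph of treewidth at most $k$ that changes by insertions and deletions of edges. For every $\eps>0$ we give a randomized data structure with amortized update time $O_{k,\eps}(n^\eps)$ that maintains an $O(\log n)$-bit fingerprint of $G$. Isomorphic graphs always receive the same fingerprint, and non-isomorphic graphs receive different ones with high probability. So one can maintain the whole isomorphism type of the graph, and not just its $\CMSO$ type of bounded rank.

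The same construction gives a zero-error algorithm that tests isomorphism of graphs of treewidth at most $k$ in expected time $f(k)\cdot n$. This lowers the dependence on $n$ in the algorithm of Lokshtanov, Pilipczuk, Pilipczuk and Saurabh from $n^5$ to linear. Both results hold for relational structures over binary signatures.
\end{abstract}

\section{Introduction}

We study fully dynamic graphs that are structurally simple at all times, and ask how much information about such a graph can be kept up to date. This is the subject of \emph{parameterized dynamic data structures}~\cite{AMW}: an update may take time that depends arbitrarily on a parameter $k$, but it should depend only mildly on the number of vertices $n$.

The main results of the area are dynamic versions of Courcelle's Theorem. Dvo\v{r}\'ak, Kupec and T\r{u}ma~\cite{DKT} proved one for graphs of bounded treedepth; see also~\cite{Chen}. Majewski, Pilipczuk and Soko\l{}owski~\cite{MPS} proved one for bounded feedback vertex number. They repeatedly contract parts of the graph that have a small boundary, and record the logical type of each contracted part. Bounded treewidth was first handled with update time $n^{o(1)}$ by Korhonen et al.~\cite{KMNPS}, and then in logarithmic time by Korhonen.

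\begin{theorem}[\cite{Kor}]
For every $k$ and every $\CMSO$ sentence $\varphi$, one can maintain whether a dynamic graph of treewidth at most $k$ satisfies $\varphi$, in amortized time $O_{k,\varphi}(\log n)$ per update.
\end{theorem}

A type of bounded rank is a constant amount of information about the graph. The finest information one could ask for is the \emph{isomorphism type}. Here the usual dynamic programming does not apply, and the problem is hard already in the static setting. Bodlaender~\cite{Bod90} tested isomorphism of graphs of treewidth $k$ in time $O(n^{k+4.5})$. Fixed-parameter tractability remained open until Lokshtanov, Pilipczuk, Pilipczuk and Saurabh proved the following.

\begin{theorem}[\cite{LPPS}]\label{thm:lpps}
Isomorphism of graphs of treewidth at most $k$ can be tested in time $2^{O(k^5\log k)}\cdot n^5$.
\end{theorem}

Grohe, Neuen, Schweitzer and Wiebking~\cite{GNSW} improved the dependence on $k$ and obtained time $2^{k\operatorname{polylog}k}\cdot n^{O(1)}$. Linear time is classical for planar graphs~\cite{HW}, and there are special methods for treewidth $2$ and $3$~\cite{AP}. To our knowledge, for general $k$ no algorithm with running time $O_k(n^{1+o(1)})$ was known, and no data structure with sublinear update time. Dynamic isomorphism has been studied in the parallel model $\mathsf{DynFO}$, for trees~\cite{Ete} and for planar graphs~\cite{DKTVZ}, but that model allows polynomial work per update.

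\paragraph*{Our contribution.}
We show that the isomorphism type can be maintained in subpolynomial time.

\begin{theorem}\label{thm:dyn}
For all $k\in\mathbb N$ and $\eps>0$ there is a randomized data structure that maintains whether two dynamic graphs on at most $n$ vertices are isomorphic, in amortized time $O_{k,\eps}(n^\eps)$ per update. While one of the graphs has treewidth larger than $k$, it reports this instead. Negative answers are always correct, and each answer is correct with high probability.
\end{theorem}

The data structure maintains a fingerprint of each graph separately; Theorem~\ref{thm:main} is the formal statement. Computing such a fingerprint from scratch gives the optimal dependence on $n$ for the static problem.

\begin{theorem}\label{thm:static}
There is a zero-error randomized algorithm that, given two $n$-vertex graphs of treewidth at most $k$, finds an isomorphism between them or concludes that none exists, in expected time $O_k(n)$. The same task can be solved deterministically in time $O_k(n^2)$.
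\end{theorem}

The hidden factors are computable, but much larger than the one in Theorem~\ref{thm:lpps}. We leave open whether polylogarithmic update time, or deterministic linear time, is possible.

The main combinatorial result is a rule that contracts disjoint parts of a hypergraph of bounded treewidth. The rule is isomorphism-invariant and shrinks the hypergraph by any prescribed factor. Moreover, it enlarges the boundary of the region affected by an update only by a constant factor, \emph{independent of the shrinking factor}.

The scheme of contracting parts and recording what was contracted follows~\cite{MPS} and older reduction algorithms~\cite{HW,AP,BH}. It also resembles the maintenance of strings under equality tests~\cite{MSU}. We control the width through well-linked sets, as in~\cite{Kor}, and trade recourse against the number of levels, as in~\cite{GRST}. Our uncrossing arguments are in the spirit of the theory of tangles and flowers~\cite{CW}. Other borrowed ideas are credited where they are used.

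\paragraph*{Applications.}
The fingerprint does not depend on the history of updates, so it supports further queries.

\begin{corollary}
Fix $k,\ell\in\mathbb N$ and $\eps>0$. For a dynamic graph $G$ of treewidth at most $k$ and any sequence of $n^{O(1)}$ operations, the following queries can be supported with high probability, in amortized time $O_{k,\ell,\eps}(n^\eps)$ per operation:
\begin{itemize}[nosep]
\item is $G$ isomorphic to one of its earlier versions; and
\item does some automorphism of $G$ map a given $\ell$-tuple of vertices to another given $\ell$-tuple?
\end{itemize}
\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:main}. For the first query, keep all past fingerprints in a search tree. For the second, mark each of the two tuples in turn with $\ell$ unary predicates and compare the fingerprints.
\end{proof}

\section{Overview}

\paragraph*{Contraction.}
We view the graph as a hypergraph. A set of edges with a small boundary can be replaced by a single edge on that boundary, labeled with a hash of the isomorphism type of the set. For every $T$, a tree decomposition yields a partition into $O_k(n/T)$ sets with small boundaries. However, this partition is not isomorphism-invariant, and an invariant partition into small sets may be useless, as a long cycle shows. So we must contract pieces of unbounded size.

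\paragraph*{Bundles and clusters.}
We process the boundary sizes $j$ in decreasing order, and contract two kinds of pieces. A \emph{bundle} consists of many small sets attached to the same $j$ vertices. For the second kind, consider the small connected sets with boundary size $j$ that cannot be covered by a few small sets with smaller boundaries. Two of them are adjacent if they overlap substantially, and the connected components of this relation are the \emph{clusters}. By submodularity, the union of a cluster has boundary size at most $j$, and different clusters barely overlap. After these contractions, a cover by small sets with boundary size $j$ turns into a cover with boundary size $j-1$ that is only a constant times larger.

\paragraph*{Stability.}
Whether a set is contracted depends on the small connected sets around it, and their number grows with $T$. But a bound on important separators shows that their \emph{union} has a boundary of size independent of $T$. So in each round the boundary of the affected region grows by a factor that depends on $k$ only. There are $O(\log n/\log T)$ rounds, so the total growth is at most $n^\eps$ when $T$ is a large enough constant.

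\paragraph*{Fingerprints.}
It remains to hash a large cluster. A set with boundary size $j$ cannot cut through a cluster in three disjoint places. It follows that once a root is fixed, the cluster can be traversed in an $\MSO$-definable way and written as a word. There may be no canonical root, so we sum a polynomial over all roots. The polynomial reads only $O(\log n)$ positions of the word. This is enough to prevent cancellation, and it lets us maintain the sum by dynamic programming on an arbitrary tree decomposition.

\section{Preliminaries}

We use the word RAM with words of $\Theta(\log n)$ bits and constant-time access to random words. The notation $O_{\bar c}(\cdot)$ hides factors bounded by a computable function of $\bar c$. A \emph{structure} is a finite relational structure over a fixed signature $\Sigma$ of arity at most $2$. Its treewidth is that of its Gaifman graph.

\subsection{Hypergraphs}

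A \emph{hypergraph} $H$ is a finite multiset $E(H)$ of \emph{edges}. An edge $e$ has a finite, possibly empty, vertex set $V(e)$, and a label $\lambda(e,\tau)$ for every enumeration $\tau$ of $V(e)$. Labels are linearly ordered. An isomorphism consists of bijections on vertices and on edges that preserve incidences and labels.

For a structure $\A$, the hypergraph $H(\A)$ has one edge with no vertices, one edge $\{v\}$ for each element $v$, and one edge for each edge of the Gaifman graph. The label $\lambda(e,\tau)$ is the atomic type of the tuple $\tau$. Then $\A\cong\A'$ if and only if $H(\A)\cong H(\A')$.

\paragraph*{Boundaries.}
Unless stated otherwise, a \emph{set} is a set of edges. We write $\co A$ for $E(H)\setminus A$ and $V(A)$ for $\bigcup_{e\in A}V(e)$. The \emph{boundary} of $A$ is $\bnd A=V(A)\cap V(\co A)$, and its \emph{order} is $\ord(A)=|\bnd A|$. The other vertices of $V(A)$ are \emph{inner}. The boundary of a Boolean combination of sets is contained in the union of their boundaries. The function $\ord$ is symmetric and submodular, which gives two rules:
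\begin{align}
\ord(A\cap X)\ge\ord(A)&\ \Longrightarrow\ \ord(X\cup A)\le\ord(X),\label{eq:add}\\
\ord(A\setminus X)\ge\ord(A)&\ \Longrightarrow\ \ord(X\setminus A)\le\ord(X).\label{eq:rem}
\end{align}

\paragraph*{Connectivity.}
Join two edges of $A$ if they share an inner vertex of $A$. The resulting connected classes are the \emph{components} of $A$, and $A$ is \emph{connected} if it has exactly one. Components are connected, and a union $K$ of components has $\bnd K=V(K)\cap\bnd A$. We say that $A$ \emph{crosses} $X$ if $A$ meets both $X$ and $\co X$. We use the following fact constantly: \emph{if a connected set $A$ crosses $X$, then some inner vertex of $A$ lies in $\bnd X$.}

\paragraph*{Contraction.}
Let a family of disjoint nonempty sets be given; we call them \emph{pieces}. To \emph{contract} them is to replace each piece $P$ by one edge with vertex set $\bnd P$. The pieces and the remaining single edges are the \emph{parts}. Contraction preserves the boundary of every union of parts.

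A set $A$ is \emph{well-linked} if it has no partition into two sets that both have order less than $\ord(A)$. From now on fix $k$ and put $w=3k+3$. A hypergraph is \emph{tame} if its edges have at most $w$ vertices and its well-linked sets have order at most $w$. It is \emph{narrow} if it arises from a tame hypergraph by deleting edges. The arguments in the next lemma are known; compare~\cite{Kor}.

\begin{lemma}\label{lem:tame}
\begin{enumerate}[label=(\alph*),nosep]
\item If $\A$ has treewidth at most $k$, then $H(\A)$ is tame.
\item Contracting well-linked pieces in a tame hypergraph gives a tame hypergraph.
\item The incidence graph of a narrow hypergraph $H$ has treewidth $O(w)$. For all $F\subseteq E(H)$ and integers $t\ge1$, one can partition $E(H)$ into $O(1+|F|/t)$ sets of order at most $4w$, each containing at most $t$ edges of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\ord(A)>3k+3$. The Gaifman graph has a separation $(L,R)$ of order at most $k+1$ such that each of $L\setminus R$ and $R\setminus L$ contains at most two thirds of $\bnd A$. Partition $A$ into the edges within $L$ and the others. Both sets have order at most $\frac23\ord(A)+k+1<\ord(A)$.

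(b) New edges have at most $w$ vertices, as the pieces are well-linked. Let $A$ be a union of parts that is not well-linked before contraction, as witnessed by $(X,Y)$. For a piece $P\subseteq A$ we have, say, $\ord(P\cap X)\ge\ord(P)$. By \eqref{eq:add} and \eqref{eq:rem}, the partition $(X\cup P,Y\setminus P)$ is again a witness. Doing this for every piece shows that $A$ is not well-linked after contraction.

(c) Deleting edges does not increase orders, so assume that $H$ is tame. Every set $A$ with $|A|\ge2$ and $\ord(A)\le2w$ splits into two nonempty sets of order at most $2w$. Indeed, if $\ord(A)\le w$ we split off one edge, and otherwise $A$ is not well-linked. Starting from $E(H)$, we get a binary tree of sets of order at most $2w$ whose leaves are the single edges. This gives the bound on treewidth.

Call a node heavy if it contains more than $t$ edges of $F$. We may assume that the root is heavy. The heavy nodes form a tree with at most $|F|/t$ leaves, and hence $O(|F|/t)$ maximal non-branching paths. Along each path, greedily merge consecutive non-heavy children into groups with at most $t$ edges of $F$. Each group is a node or a difference of two nodes, so it has order at most $4w$. Two consecutive groups together contain more than $t$ edges of $F$, which bounds the number of groups.
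\end{proof}

The next lemma is a variant of the anti-isolation argument of Marx and Razgon; see~\cite[Chapter 8]{book}. It uses the following fact from the same chapter. For non-adjacent vertices $v,z$ of a graph, there are at most $4^j$ \emph{important} $v$--$z$ vertex separators of size at most $j$. For every $v$--$z$ separator of size at most $j$, the component of $v$ that it leaves is contained in the component of $v$ left by one of these.

\begin{lemma}\label{lem:union}
Let $N$ be the union of any family of connected sets of order at most $j$ that have a common inner vertex $v$. Then $\ord(N)\le j4^j$.
\end{lemma}
\begin{proof}
Turn every edge into a clique, and add a vertex $z$ adjacent to all of $\bnd N$. Let $x\in\bnd N$, and take $A$ in the family with $x\in V(A)$. No inner vertex of $A$ lies in $\bnd N$. So $\bnd A$ separates $v$ from $z$, and the component of $v$ consists of the inner vertices of $A$. Take an important separator of size at most $j$ whose component of $v$ contains this one. The vertex $x$ is adjacent to that component and to $z$, so it belongs to the separator. Hence $\bnd N$ is covered by at most $4^j$ sets of size at most $j$.
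\end{proof}

\subsection{Weighted dynamic programming}

Korhonen~\cite{Kor} proves the following for an $N$-vertex graph that is initially edgeless and always has treewidth at most $\kappa$. Under edge insertions and deletions, one can maintain a binary tree decomposition of width at most $9\kappa+8$, together with the run of any bottom-up automaton that spends time $\rho$ per node. Initialization takes time $O_\kappa(\rho N)$ and an update takes amortized time $O_\kappa(\rho\log N)$. We need a routine consequence.

\begin{lemma}\label{lem:dp}
Fix $\kappa$ and an $\MSO$ formula $\varphi(\bar X)$. Let $\B$ be a binary relational structure with $N$ elements and treewidth at most $\kappa$, and let $q\ge2$. Over a prime field of size $N^{O(1)}$, put
\[
Z=\sum_{\bar X:\ \B\models\varphi(\bar X)}\ \ \sum_{s\colon V(\B)\to[q]}\ \ \prod_a W_a .
\]
Here $a$ ranges over elements and arcs. The weight $W_a$ is computable in constant time from data stored at $a$, the membership of $a$ in the sets $\bar X$, and the values of $s$ on $a$.

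Then $Z$ can be maintained under changes of tuples and data in amortized time $q^{O(1)}\log N$, after initialization in time $q^{O(1)}N$. So can an element satisfying a fixed $\MSO$ formula. Statically, in time $q^{O(1)}N$ one can build an arithmetic circuit that computes $Z$ from the weights, and find a satisfying assignment of $\varphi$ if one exists.
\end{lemma}
\begin{proof}
Use the standard dynamic programming for $\MSO$-definable sums~\cite{CMR}. The table at a node is indexed by the values of $s$ on the bag and by the bounded-rank type of the partial assignment. It has $q^{O(1)}$ entries, each holding a partial sum or a witness. In the dynamic case, store all predicates and data on edges of the underlying graph, using a pendant edge for those of an element. A change of data is then a deletion followed by an insertion. In the static case, compute a tree decomposition in linear time~\cite{Bod96}.
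\end{proof}

\section{Statement of the main result and proof strategy}

\begin{theorem}\label{thm:main}
Fix a binary signature $\Sigma$, numbers $k,a\in\mathbb N$, and $\eps>0$; hidden constants may depend on these. Given $n$, in expected time $O(n)$ one can sample a function $\fp$ from $\Sigma$-structures with at most $n$ elements and treewidth at most $k$ to strings of $O(\log n)$ bits, such that:
\begin{itemize}[nosep]
\item if $\A\cong\A'$, then $\fp(\A)=\fp(\A')$; and
\item if $\A\not\cong\A'$, then $\Pr[\fp(\A)=\fp(\A')]\le n^{-a}$.
\end{itemize}
There is a data structure that maintains $\fp(\A)$ for an initially empty structure $\A$, under insertions and deletions of tuples and of isolated elements. It reports \emph{Treewidth too large} while the treewidth exceeds $k$. Initialization takes time $O(n^{1+\eps})$, and the amortized update time is $O(n^\eps)$.
\end{theorem}

Theorem~\ref{thm:dyn} follows by running two copies with the same $\fp$. It holds also against an adaptive adversary who sees only the answers: until the first wrong answer, she issues the same operations as she would against an error-free data structure.

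Section~\ref{sec:contraction} defines two kinds of \emph{steps}: $\Bundle_{j,t}$ for $j\ge0$, and $\Cluster_{j,t}$ for $j\ge1$. A step selects pieces and contracts them. Each piece $P$ comes with a \emph{context}, which is a set containing $P$ together with some additional structure. A \emph{legal labeling} gives the new edge, for each enumeration $\sigma$ of $\bnd P$, a label that depends only on the isomorphism type of the context with $\sigma$ distinguished. New labels also carry the serial number of the step, so they differ from all older labels.

For $T\ge1$ put $t_j=2^{4w-j}T$. A \emph{round with parameter $T$} applies $\Bundle_{j,t_j}$ and then $\Cluster_{j,2t_j}$, for $j=4w,\dots,1$, and ends with $\Bundle_{0,t_0}$. So it has $8w+1$ steps.

\begin{definition}
Let $b\ge1$. Hypergraphs $H$ and $H'$ are \emph{$(b,s)$-close} if they have a common set $O$ of labeled edges such that $O$ has the same boundary in both, $\ord(O)\le b$, and each of them has at most $s$ edges outside $O$.
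\end{definition}

In this situation every subset of $O$ has the same boundary in $H$ and in $H'$. If narrow hypergraphs differ by the insertion, deletion or relabeling of one edge $e$, then they are $(w^2,w+1)$-close. To see this, leave out of $O$ the edge $e$ and, for each vertex of $e$, one other incident edge if there is any.

\begin{lemma}[Contraction Lemma]\label{lem:contraction}
There is a constant $C\ge2$, depending only on $w$, such that the following holds for all $j\le4w$, all $t,T\ge1$, and all legal labelings.
\begin{enumerate}[label=(\alph*),nosep]
\item The pieces of a step are disjoint and well-linked. They and their contexts are defined in an isomorphism-invariant way.
\item A round with parameter $T$ turns a tame hypergraph with $m>T$ edges into one with at most $Cm/T$ edges. If $1\le m\le T$, the result is a single edge with no vertices.
\item A step maps $(b,s)$-close narrow hypergraphs to $(Cb,\,s+O_{w,t}(b))$-close hypergraphs.
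\end{enumerate}
\end{lemma}

A labeling is \emph{faithful} on $H,H'$ if the following holds. Whenever pieces $P$ of $H$ and $P'$ of $H'$ get equal labels for boundary enumerations $\sigma,\sigma'$ of equal length, some isomorphism from $P$ to $P'$ maps $\sigma$ to $\sigma'$. In that case every isomorphism between the contracted hypergraphs \emph{lifts} to an isomorphism between $H$ and $H'$, by gluing the isomorphisms of the pieces.

\begin{lemma}[Fingerprint Lemma]\label{lem:fingerprint}
Fix a step and $a\in\mathbb N$, and let $n$ be large enough. Consider narrow hypergraphs with $O(n)$ edges and labels of $O(\log n)$ bits. There are two random legal labelings, each with labels of $O_a(\log n)$ bits and each faithful on any fixed pair with probability at least $1-n^{-a}$, with the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item The first can be sampled in expected time $O(\sqrt n\log n)$. After initialization in time $n\log^{O(1)}n$, the output of the step can be maintained under edge insertions and deletions. An update takes amortized time $\log^{O(1)}n$ and produces $O(1)$ insertions and deletions in the output.
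\item The second can be sampled in expected time $O(\sqrt n)$. The output of the step can be computed in expected time linear in the number of edges. Within the same time one can lift a given isomorphism between two outputs, or report failure. For a fixed pair of inputs, failure is possible only on an event of probability at most $n^{-a}$.
\end{enumerate}
Moreover, given two hypergraphs with at most $m$ edges, one can deterministically in time $O(m^2)$ perform the step with a legal labeling that is faithful on them, and lift an isomorphism.
\end{lemma}

These lemmas are proved in Sections~\ref{sec:contraction} and~\ref{sec:fingerprint}. We first derive the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large. Let $T\ge C^2$ be a constant to be chosen. The hypergraph $H_0=H(\A)$ has $O(n)$ edges. Apply $L=2\log n/\log T+O(1)$ rounds, and let $H_1,\dots,H_K$ be the results of the $K=(8w+1)L$ steps. For each step, sample independently the first labeling of the Fingerprint Lemma, with $a+1$ in place of $a$. All $H_i$ are tame by Lemma~\ref{lem:tame}. By Lemma~\ref{lem:contraction}(b), $H_K$ is a single edge with no vertices. Let $\fp(\A)$ be its label.

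Every step is isomorphism-invariant, and hence so is $\fp$. Now fix $\A$ and $\A'$. The inputs of a step do not depend on the randomness of that step. So with probability at least $1-Kn^{-a-1}\ge1-n^{-a}$ all labelings are faithful. Then $\fp(\A)=\fp(\A')$ implies $\A\cong\A'$, by lifting $K$ times.

For the data structure, assume first that the treewidth never exceeds $k$. We keep an instance of Lemma~\ref{lem:fingerprint}(a) for each step. Consider one update, and let $H_i$ and $H_i'$ be the hypergraphs before and after it. Given the multiset difference between $H_i$ and $H_i'$, we pass it to the instance for step $i+1$, deletions first. All intermediate hypergraphs are narrow. We collect the changes of the output and cancel insertions against deletions of equal edges. What remains is exactly the difference between $H_{i+1}$ and $H_{i+1}'$.

The hypergraphs $H_0$ and $H_0'$ are $(w^2,w+1)$-close. By Lemma~\ref{lem:contraction}(c), $H_i$ and $H_i'$ are $(C^iw^2,O_{w,T}(C^i))$-close. So the amortized update time is
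\[
C^K\log^{O(1)}n=n^{2(8w+1)\log C/\log T}\cdot\log^{O(1)}n .
\]
Since $C$ does not depend on $T$, this is $O(n^\eps)$ for a large enough $T$.

We remove the promise by postponing insertions~\cite{EGIS,Chen}. An insertion raises the treewidth by at most one. So an instance of the data structure of~\cite{Kor} for width $k+1$, running an automaton that tests treewidth at most $k$, tells us whether to accept it. Inserted tuples enter a queue, and a deleted tuple that is still queued is just removed from it. After each update we perform queued insertions until one is rejected. Treewidth is monotone, so the queue is nonempty exactly when the treewidth exceeds $k$. This costs $O(1)$ amortized operations per update.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Take $T=C^2$, and apply the same steps to both graphs, using the second labeling with $a=1$. The number of edges halves in every round until it is at most $T$, so the expected time is $O_k(n)$. If the final labels differ, then the graphs are not isomorphic. Otherwise lift the trivial isomorphism through all steps and verify the result. If anything fails, which has probability at most $1/2$ for large $n$, start again. The deterministic algorithm uses the last assertion of Lemma~\ref{lem:fingerprint} instead.
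\end{proof}

\section{Contraction Lemma}\label{sec:contraction}

Fix $j\le4w$, $t\ge1$, and a narrow hypergraph $H$. A \emph{patch} is a connected set of size at most $2t$ and order at most $j$. Let $\Lambda$ be the graph on $E(H)$ in which two edges are adjacent if they share a vertex of degree at most $2t$. It has maximum degree at most $2wt$, and every patch is connected in $\Lambda$. Hence there is $\Delta=O_{w,t}(1)$ such that every set of at most $2t$ edges meets at most $\Delta$ patches. In particular, a vertex is an inner vertex of at most $\Delta$ patches, and so
\begin{equation}\label{eq:few}
\text{at most }\Delta\cdot\ord(X)\text{ patches cross any set }X.
\end{equation}

\subsection{Bundles}

Let $S$ be a set of $j$ vertices. Join two edges if they share a vertex outside $S$, and call the connected classes the \emph{$S$-classes}. A \emph{petal} of $S$ is a connected set of size at most $t$ whose boundary is exactly $S$. Every petal is an $S$-class, so the petals of $S$ are disjoint. Let $\beta(S)$ be their union.

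We call $S$ \emph{crowded} if it has at least $j+1$ petals and $\beta(S)$ is not contained in any set of order less than $j$ and size at most $2t$. Then $\beta(S)$ is a \emph{bundle}. The pieces of $\Bundle_{j,t}$ are the inclusion-maximal bundles. The context of a piece $\beta(S)$ is the piece itself with $S$ distinguished.

\begin{lemma}\label{lem:bundles}
\begin{enumerate}[label=(\alph*),nosep]
\item If $S\ne S'$ are crowded, then $\beta(S)$ and $\beta(S')$ are disjoint, or one is a proper subset of the other.
\item Let $P=\beta(S)$ be a bundle and $\ord(X)\le j$. Then some petal of $S$ lies in $X$ or in $\co X$. In the first case $\ord(X\cup P)\le\ord(X)$, and in the second $\ord(X\setminus P)\le\ord(X)$. Moreover, $P$ is well-linked.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Some petal of $S$ has no inner vertex in $S'$, and so lies in a single $S'$-class $D'$. This petal touches all of $S$, so $D'$ contains all edges incident with $S\setminus S'$. Symmetrically, some $S$-class $D$ contains all edges incident with $S'\setminus S$. A petal of $S'$ other than $D'$ has no inner vertex in $S$ and touches $S'\setminus S$, so it lies in $D$. Likewise, every petal of $S$ other than $D$ lies in $D'$.

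If $D$ is not a petal of $S$ and $D'$ is not a petal of $S'$, then $\beta(S)\subseteq D'$ is disjoint from $\beta(S')$. If exactly one is a petal, say $D$, then $\beta(S')\subseteq D\subsetneq\beta(S)$. If both are petals, then $D\cup D'$ contains $\beta(S)$, has size at most $2t$, and has boundary within $S\cap S'$. This is impossible, as $S$ is crowded.

(b) At most $j$ petals cross $X$, so some petal does not. Since $\bnd P\subseteq S$, every subset of $P$ that contains a petal has order at least $\ord(P)$. Now \eqref{eq:add} and \eqref{eq:rem} give the inequalities. For well-linkedness, take for $X$ one side of a supposed partition into sets of smaller order.
\end{proof}

\subsection{Clusters}

Let $j\ge1$. A set is \emph{thin} if it has order less than $j$ and size at most $t$. Let $\theta(X)\in\mathbb N\cup\{\infty\}$ be the least number of thin sets whose union contains $X$. The function $\theta$ is monotone and subadditive. If $|X|\le t$ and $\theta(X)\ge2$, then $\ord(X)\ge j$.

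A \emph{candidate} is a connected set $A$ with $|A|\le t$, $\ord(A)=j$ and $\theta(A)\ge2j+4$. Candidates $A,B$ are \emph{adjacent} if $\theta(A\cap B)\ge3$; in particular, a candidate is adjacent to itself. A \emph{cluster} is a connected component of the adjacency relation, and its candidates are its \emph{members}.

The step $\Cluster_{j,t}$ has one piece for each cluster. If $U$ is the union of the members, then the piece $P$ consists of the edges of $U$ that lie in no candidate of another cluster. The context of $P$ is $U$ together with $\bnd U$, $P$, the members, and the values of $\theta$ on subsets of members.

We say that $X$ \emph{grips} a candidate $A$ if $\theta(A\cap X)\ge2$.

\begin{lemma}\label{lem:absorb}
If $X$ grips $A$, then $\ord(X\cup A)\le\ord(X)$. If $\co X$ grips $A$, then $\ord(X\setminus A)\le\ord(X)$. If $W$ is the union of a family of candidates that is connected under adjacency, then $\ord(W)\le j$, and $\ord(X\cup W)\le\ord(X)$ for every $X$ that grips one of them.
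\end{lemma}
\begin{proof}
The first two claims are \eqref{eq:add} and \eqref{eq:rem}. A set that contains a candidate grips all adjacent candidates, so the family can be added to $X$ one candidate at a time. Taking one of the candidates for $X$ gives $\ord(W)\le j$.
\end{proof}

The next two lemmas say that non-adjacent candidates overlap very little, however many of them there are.

\begin{lemma}\label{lem:overlap}
Let $A$ be a candidate and $\mathcal B$ a family of candidates not adjacent to $A$. Then $\theta(A\cap\bigcup\mathcal B)\le2j$.
\end{lemma}
\begin{proof}
For $\mathcal I\subseteq\mathcal B$ put $A_{\mathcal I}=A\setminus\bigcup\mathcal I$. The set $\co A$ grips every $B\in\mathcal B$. Removing these sets from $A$ one at a time, we get $\ord(A_{\mathcal I})\le j$ by Lemma~\ref{lem:absorb}.

We use induction on $|\mathcal B|$. The induction hypothesis and subadditivity give $\theta(A\cap\bigcup\mathcal B)\le2j+2$. So $\theta(A_{\mathcal B})\ge2$, and $\ord(A_{\mathcal B})=j$. Every vertex of $\bnd A_{\mathcal B}$ is incident with an edge outside $A$ or with an edge of some $B\in\mathcal B$. Choosing at most one such $B$ per vertex gives $\mathcal I$ with $|\mathcal I|\le j$ and $\bnd A_{\mathcal B}\subseteq\bnd A_{\mathcal I}$. By the bounds on the orders, the two boundaries are equal.

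Suppose that some $B\in\mathcal B$ meets $A_{\mathcal I}$. As $B\not\subseteq A$, it crosses $A_{\mathcal I}$, so it has an inner vertex in $\bnd A_{\mathcal I}=\bnd A_{\mathcal B}$. This vertex is incident with an edge of $A_{\mathcal B}$, which is not in $B$, a contradiction. Hence $A\cap\bigcup\mathcal B=A\cap\bigcup\mathcal I$, and $2j$ thin sets cover this set.
\end{proof}

\begin{lemma}\label{lem:triple}
No edge lies in three pairwise non-adjacent candidates. Consequently, for every set $X$, at most $2\ord(X)$ clusters have a member that crosses $X$.
\end{lemma}
\begin{proof}
Suppose that $A_1,A_2,A_3$ are pairwise non-adjacent and $I=A_1\cap A_2\cap A_3\ne\emptyset$. Let $Q_i$ be $A_i$ minus the other two sets. Then $\theta(Q_i)\ge2j\ge2$, so $\ord(Q_i)\ge\ord(A_i)$. For a vertex $x$, let $q(x)$ count the indices $i$ with $x\in\bnd Q_i$, and let $a(x)$ count those with $x\in\bnd A_i$.

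We have $q(x)\le a(x)$. Indeed, if $q(x)\ge2$, then $x\in\bnd Q_i$ implies $x\in\bnd A_i$. If $q(x)=1$, then $x$ is on the boundary of a Boolean combination of the $A_i$, so $a(x)\ge1$.

The set $A_1$ crosses $I$, so some inner vertex $x$ of $A_1$ lies in $\bnd I$. It is not incident with $Q_2$ or $Q_3$. If it is incident with $Q_1$, then $q(x)=1$ and $x\in\bnd A_2\cap\bnd A_3$. Otherwise $q(x)=0$ and $a(x)\ge1$. In both cases $q(x)<a(x)$. Summing over all vertices gives $\sum_i\ord(Q_i)<\sum_i\ord(A_i)$, a contradiction.

The second claim follows because candidates with a common inner vertex have a common edge.
\end{proof}

\begin{lemma}\label{lem:pieces}
Consider a cluster with union $U$ and piece $P$.
\begin{enumerate}[label=(\alph*),nosep]
\item $\ord(P)\le\ord(U)\le j$, every candidate contained in $U$ is a member, and $|U\setminus P|\le j\Delta t$.
\item $\theta(A\setminus P)\le2j$ for every member $A$.
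\item $P$ is nonempty and well-linked, and $Y\setminus P$ is thin for every thin set $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:absorb}, $\ord(U)\le j$. By Lemma~\ref{lem:overlap}, $\co U$ grips every candidate of another cluster. So no such candidate is contained in $U$, and removing them one at a time does not increase the order. Those that meet $U$ cross it, and \eqref{eq:few} completes (a). Part (b) is Lemma~\ref{lem:overlap}.

For (c), fix a member $A$. By (b), $\theta(A\cap P)\ge4$. By Lemma~\ref{lem:absorb}, every $X\subseteq U$ that grips $A$ has $\ord(X)\ge\ord(U)\ge\ord(P)$. In each partition of $P$ into two sets, one of them grips $A$, so $P$ is well-linked. If $Y$ is thin, then $P\setminus Y$ grips $A$, and \eqref{eq:rem} gives $\ord(Y\setminus P)\le\ord(Y)$.
\end{proof}

Lemmas~\ref{lem:bundles} and~\ref{lem:pieces} prove part (a) of the Contraction Lemma.

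\subsection{Progress}

A \emph{$(j,t)$-cover} is a family of sets whose union is the whole edge set, and in which each set is a singleton or has order at most $j$ and size at most $t$. Covers are used only in the analysis and need not be invariant.

\begin{lemma}\label{lem:cover}
Let $j\ge1$, and let $H$ have a $(j,t)$-cover with $N$ sets. After $\Bundle_{j,t}$ and $\Cluster_{j,2t}$, there is a $(j-1,2t)$-cover with $O_j(N)$ sets.
\end{lemma}
\begin{proof}
In this proof \emph{thin} means order less than $j$ and size at most $2t$, as in the step $\Cluster_{j,2t}$.

\emph{Splitting the cover.} Let $X$ be a set of the cover with order $j$, and put $S=\bnd X$. Group the components of $X$ whose boundary is not all of $S$ by a missing vertex. This gives at most $j$ thin sets. The other components are petals of $S$. If there are more than $j$ of them, then either $S$ is crowded and they lie in one piece, or they lie in one thin set. So $H$ is covered by $O_j(N)$ sets, each of which is contained in a part, or thin, or connected with order $j$ and size at most $t$.

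\emph{Contracting bundles.} A set contained in a part becomes a singleton. Let $X$ be one of the connected sets, not contained in a part, and suppose that it meets a piece $\beta(S)$. Then $X$ crosses a petal, so it has an inner vertex in $S$, and so it meets all petals of $S$. By Lemma~\ref{lem:bundles}(b), it contains a petal. Hence we can add to $X$ all the pieces it meets without increasing its order. After contraction, the resulting set is still connected and has at most $|X|$ edges.

If $X$ is thin, add to it every piece that has a petal inside $X$. Each other piece that meets $X$ has a petal crossing $X$, so there are fewer than $j$ of them. Remove them from $X$ and put them in the cover as singletons. By Lemma~\ref{lem:bundles}(b), the order of $X$ does not increase, so after contraction it is thin.

We now have a cover with $N'=O_j(N)$ sets, each a singleton, thin, or connected with order $j$ and size at most $2t$. A set of the last kind that is not a candidate can be replaced by $2j+3$ thin sets. So we may assume that the cover consists of singletons, thin sets and candidates.

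\emph{Contracting clusters.} Every cluster has a member $A$ that meets some set $X$ of the cover. A singleton $X$ accounts for at most two clusters, by Lemma~\ref{lem:triple}. For any other $X$, at most $2j$ clusters have a member crossing $X$. If $A\subseteq X$, then $X$ is not thin, so it is a candidate of the same cluster as $A$. Hence there are at most $(2j+1)N'$ clusters.

Put all their pieces in the new cover as singletons, and keep the old singletons that are not contracted. By Lemma~\ref{lem:pieces}(b), each candidate of the cover can now be replaced by $2j$ thin sets. Finally, remove all pieces from all thin sets. These stay thin by Lemma~\ref{lem:pieces}(c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contraction}(b)]
Let $m>T$. By Lemma~\ref{lem:tame}(c) there is a $(4w,T)$-cover with $O(m/T)$ sets. By Lemma~\ref{lem:cover}, before the last step there is a $(0,t_0)$-cover with $O_w(m/T)$ sets. The last step contracts all components with at most $t_0$ edges into one edge with no vertices. Only singletons of the cover can remain beside it. If $m\le T$, this step contracts everything.
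\end{proof}

\subsection{Stability}

Call a set $S$ of $j$ vertices \emph{exposed by $X$} if $S\subseteq\bnd X$ and some petal of $S$ is contained in $X$.

\begin{lemma}\label{lem:exposed}
Every set $X$ exposes $O_w(1+\ord(X))$ sets.
\end{lemma}
\begin{proof}
Let $F$ contain two edges at each vertex of $\bnd X$, and apply Lemma~\ref{lem:tame}(c) with $t=1$. We get a partition into $O(1+\ord(X))$ sets $Y$ of order at most $4w$, none of which has an inner vertex in $\bnd X$. Let $Q\subseteq X$ be a petal of an exposed set $S$. If $Q\subseteq Y$ for some $Y$, then $S\subseteq\bnd Y$, which leaves $2^{4w}$ options per $Y$. Otherwise $Q$ has an inner vertex in some $\bnd Y$. The inner vertices of $Q$ are exactly its vertices outside $\bnd X$, so any one of them determines $Q$. This leaves $4w$ options per $Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contraction}(c)]
Let $O_0$ witness that $H$ and $H'$ are $(b,s)$-close. For $i=0,1,2$, obtain $O_{i+1}$ from $O_i$ by removing all patches of $H$ or $H'$ that have an inner vertex in $\bnd O_i$. By Lemma~\ref{lem:union},
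\[
\ord(O_{i+1})\le(1+2j4^j)\ord(O_i).
\]
So each $O_i$ has order $O_w(b)$, and each hypergraph has $s+O_{w,t}(b)$ edges outside it. By construction,
\begin{equation}\label{eq:hop}
\text{every patch of $H$ or $H'$ that meets $O_{i+1}$ is contained in $O_i$.}
\end{equation}

Let $X\subseteq O_1$, and let $Y$ have order less than $j$ and size at most $2t$ in either hypergraph. Discarding the components of $Y$ that miss $X$ does not increase its order. By \eqref{eq:hop}, what remains lies in $O_0$. So $\theta(X)$ is the same in $H$ and $H'$, and so is the existence of such a set $Y$ containing $X$.

It suffices to find $O^*\subseteq O_0$ of order $O_w(b)$ with two properties:
\begin{enumerate}[label=(\roman*),nosep]
\item every piece of either hypergraph that meets $O^*$ is contained in $O^*$, and is a piece of both, with the same context;
\item each hypergraph has $s+O_{w,t}(b)$ parts outside $O^*$.
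\end{enumerate}
Indeed, the image of $O^*$ then witnesses the closeness of the outputs.

\emph{The cluster step.} By \eqref{eq:hop}, the candidates that meet $O_2$ are the same in $H$ and $H'$, and so is the adjacency between them. Call a cluster of either hypergraph \emph{safe} if its union is contained in $O_2$, and \emph{crossing} if its union crosses $O_2$. A safe cluster is a cluster of both hypergraphs, with the same piece and the same context. A crossing cluster has a member that crosses $O_2$, because adjacent members intersect. By Lemma~\ref{lem:triple}, there are at most $4\ord(O_2)$ crossing clusters in total.

Let $O^*$ be $O_2$ minus their unions. It has order $O_w(b)$. The pieces of safe clusters lie in $O^*$, and all other pieces avoid it, which gives (i). An edge of $O_2\setminus O^*$ lies in a common candidate that belongs to no safe cluster. So in each hypergraph it lies in the union of a crossing cluster. Such a union consists of at most $1+j\Delta t$ parts by Lemma~\ref{lem:pieces}(a), which gives (ii).

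\emph{The bundle step.} Call a piece $\beta(S)$ of either hypergraph \emph{bad} if $S$ is exposed by $O_2$ or the piece crosses $O_3$. If it crosses $O_3$, then one of its petals crosses $O_3$, or $S$ is exposed by $O_3$. By disjointness of the pieces and Lemma~\ref{lem:exposed}, there are $O_w(b)$ bad pieces. Let $O^*$ be $O_3$ minus all bad pieces. It has order $O_w(b)$.

Let $P=\beta(S)$ be a piece of $H$ that meets $O^*$. It is not bad, so $P\subseteq O_3$. As $S$ is not exposed by $O_2$, every petal of $S$ in $H'$ meets $O_2$, and hence lies in $O_1$. So $S$ has the same petals in both hypergraphs, and it is crowded in both. Thus $P$ lies in a piece $P'$ of $H'$. By the symmetric argument, $P'$ is a bundle of $H$, so $P'=P$. It follows that $P$ avoids all bad pieces, and (i) holds.

For (ii), let $\beta(S)$ be a bad piece of $H'$. Its petals that meet $O_3$ are also petals of $S$ in $H$. In $H$, the petals of $S$ either lie in one piece or have at most $\max(j,2)\cdot t$ edges in total. So $O_3\setminus O^*$ meets $O_{w,t}(b)$ parts of $H$, and likewise of $H'$.
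\end{proof}

\section{Fingerprint Lemma}\label{sec:fingerprint}

In this section hidden constants may depend on $w$, $t$ and $a$. Most of the work concerns the cluster step. Fix a cluster with union $U$ and piece $P$. \emph{Distance} refers to the graph on $U$ in which two edges are adjacent if they lie in a common member. This graph has bounded degree. All objects defined in Sections~\ref{sec:runs} and~\ref{sec:words} depend only on the context of $P$.

\subsection{Traversing a cluster}\label{sec:runs}

A set $X$ \emph{splits} a candidate if both $X$ and $\co X$ grip it. By subadditivity,
\begin{equation}\label{eq:pass}
\text{if $A,B$ are adjacent and $\co X$ does not grip $A$, then $X$ grips $B$.}
\end{equation}

\begin{lemma}\label{lem:three}
A set $X$ of order at most $j$ does not split three pairwise disjoint candidates.
\end{lemma}
\begin{proof}
Suppose that it splits disjoint $B_1,B_2,B_3$. The vertices incident with both $B_i\cap X$ and $B_i\setminus X$ lie in $\bnd X$. Say that $a_i$ of them are in $\bnd B_i$ and $b_i$ are inner vertices of $B_i$. By connectivity, $b_i\ge1$. Also,
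\[
2j\le\ord(B_i\cap X)+\ord(B_i\setminus X)=j+a_i+2b_i .
\]
An inner vertex of one $B_i$ is not incident with the others. If $b_1$ is the smallest of the $b_i$, then
\[
\ord(X)\ge a_1+b_1+b_2+b_3>a_1+2b_1\ge j,
\]
a contradiction.
\end{proof}

A \emph{seed} is a pair $(X_0,B_0)$, where $X_0\subseteq U$ has order at most $j$ and $B_0$ is a member split by $X_0$. Let $X_i$ be the union of $X_{i-1}$ and all members that are split by $X_{i-1}$ and disjoint from $B_0$. We stop when there is no such member. This is the \emph{run} of the seed. Its \emph{layers} are $L_0=X_0$ and $L_i=X_i\setminus X_{i-1}$.

\begin{lemma}\label{lem:run}
Every $X_i$ has order at most $j$. For $i\ge1$, the members added in step $i$ pairwise intersect, and each of them meets $L_{i-1}$.
\end{lemma}
\begin{proof}
The bound on the order follows from Lemma~\ref{lem:absorb}. As $X_i\cap B_0=X_0\cap B_0$, every $X_i$ splits $B_0$. So Lemma~\ref{lem:three} gives the second claim. A member added in step $1$ meets $X_0$. If a member added in step $i\ge2$ avoided $L_{i-1}$, it would be split by $X_{i-2}$ and would have been added earlier.
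\end{proof}

Let $g\ge1$ be a constant. A \emph{plan} consists of:
\begin{itemize}[nosep]
\item an edge $e\in U$, called the \emph{root};
\item a sequence of at most $g$ seeds, all of whose edges are within distance $g$ of $e$, and whose runs together cover all but at most $g$ edges of $U$; and
\item an ordering of the uncovered edges.
\end{itemize}
Each edge is the root of $O_g(1)$ plans.

\begin{lemma}\label{lem:plan}
There is $g=O_{w,t}(1)$ such that every edge of $U$ is the root of a plan.
\end{lemma}
\begin{proof}
Let $A_0$ be a member containing the given edge. Take a breadth-first search tree of the cluster, rooted at $A_0$, and put $d=2(j+1)\Delta^2+2$. There are $O(1)$ members of depth at most $d$. So it suffices to find, for each tree path $A_0,\dots,A_d$, a seed made of edges of these sets whose run covers all but $O(1)$ descendants of $A_d$.

The set $W=A_0\cup\dots\cup A_d$ has order at most $j$. A member of depth at least $d+2$ is adjacent to no $A_i$, so by Lemma~\ref{lem:overlap} it is not contained in $W$. By \eqref{eq:few}, at most $j\Delta$ such members meet $W$. Also, $A_d$ has at most $\Delta$ children. Hence at most $(j+1)\Delta^2$ of the sets $A_i$ meet a proper descendant of $A_d$. By the choice of $d$, there is $p\in\{2,\dots,d\}$ such that neither $A_{p-2}$ nor $A_{p-1}$ does.

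Put $X_0=A_p\cup\dots\cup A_d$. It has order at most $j$ and grips $A_{p-1}$. By Lemma~\ref{lem:overlap}, $\co{X_0}$ grips $A_{p-2}$. If $X_0$ does not split $A_{p-1}$, then by \eqref{eq:pass} it splits $A_{p-2}$. Let $B_0$ be one of these two sets that is split.

Let $X$ be the last set of the run of $(X_0,B_0)$. Proper descendants of $A_d$ are disjoint from $B_0$, so $X$ splits none of them. Since $A_d\subseteq X$, induction down the tree with \eqref{eq:pass} shows that each of them is gripped by $X$ and not by $\co X$. In particular, each of them meets $X$. By \eqref{eq:few}, all but $j\Delta$ of them are contained in $X$.
\end{proof}

Fix this $g$. By Lemma~\ref{lem:run}, two edges in the same layer or in consecutive layers of a run of a plan are at distance at most $2g+2$. In particular, layers have bounded size.

\subsection{Words}\label{sec:words}

A plan defines a sequence of at most $2g$ \emph{segments}: first its runs, and then its uncovered edges, each regarded as a segment with one layer. A \emph{listing} of the plan goes through the segments in order. It lists the edges of each segment layer by layer, in any order within a layer, and chooses for each entry $e$ an enumeration $\tau$ of $V(e)$. An edge may occur in several segments.

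Fix an enumeration $\sigma$ of $\bnd P$. Consider an entry $(e,\tau)$, and let $Y$ be the set of edges in earlier entries. The set $Y$ is a union of at most $g$ sets of order at most $j$ and of $O(1)$ edges, so $\ord(Y)=O(1)$. If $e\in Y$, the \emph{letter} of the entry is blank. Otherwise it consists of the label $\lambda(e,\tau)$, a bit telling whether $e\in P$, and the following data for each vertex $v$ in the order $\tau$:
\begin{itemize}[nosep]
\item the rank of $v$ in $\bnd Y$, ordered by first occurrence in the listing, or $0$ if $v\notin\bnd Y$;
\item a bit telling whether $v\in\bnd(Y\cup\{e\})$; and
\item the position of $v$ in $\sigma$, or $0$ if $v\notin\bnd P$.
\end{itemize}
Apart from the label, a letter takes $O(1)$ values. The letters, divided into segments, form the \emph{word} of the listing.

Reading the word from left to right, one can keep track of $\bnd Y$ and rebuild $U$ together with $P$ and $\sigma$. Hence \emph{the word determines the isomorphism type of $(P,\sigma)$}.

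Order the letters by label first and by the remaining data second. A listing is \emph{minimal} if its word is lexicographically least among all listings of the same plan. The \emph{profile} of $(P,\sigma)$ is the multiset with one word for each pair of a plan and a minimal listing of it. The \emph{profile at $e$} uses only the plans with root $e$.

By Lemma~\ref{lem:plan}, all these multisets are nonempty. Each plan contributes only one distinct word. So the profile has $O(n)$ distinct words, and the profile at $e$ has $O(1)$. Multiplicities are at most $2^{O(n)}$, since a listing has $O(n)$ entries with $O(1)$ choices for each.

\subsection{Random labels}

Write each letter $\alpha$ with a fixed number of digits $\alpha_1,\alpha_2,\dots$ in base $\lceil\sqrt n\rceil$; a constant number suffices. For a segment number $s$ and $l\ge0$, put $y_{s,l}(\alpha)=\prod_i z_{s,l,i,\alpha_i}$, where the $z$'s are variables. Different letters give different monomials.

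Fix $r\in\mathbb N$, and take further variables $x_{s,l}$. For a word $u$, let $u^s_i$ be the $i$-th letter of its $s$-th segment. Define
\[
\Phi_r(u)=\prod_s\ \sum_{I}\ \prod_i x_{s,l(i)}\prod_{i\in I}y_{s,l(i)}(u^s_i).
\]
Here $i$ ranges over the positions of segment $s$, the set $I$ ranges over sets of at most $r$ such positions, and $l(i)=|\{i'\in I: i'<i\}|$. We say that the positions in $I$ are \emph{read}. For a multiset of words, $\Phi_r$ is the sum over its elements.

The following halving argument appears in deterministic sampling~\cite{Vis} and in identity testing for sparse noncommutative polynomials~\cite{AJMR}.

\begin{lemma}\label{lem:halving}
Let $\Pi,\Pi'$ be nonempty multisets of words with no common word and with at most $2^r$ distinct words in total. Then some coefficient of $\Phi_r(\Pi)-\Phi_r(\Pi')$ equals, up to sign, the multiplicity of one of these words.
\end{lemma}
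\begin{proof}
A monomial of $\Phi_r(u)$ determines the lengths of the segments, the positions read, and the letters there. Conversely, these data determine the monomial. So its coefficient in $\Phi_r(\Pi)$ counts the words of $\Pi$ that agree with the data.

Start with all words of $\Pi$ and $\Pi'$ that have the same segment lengths as some fixed one. While more than one distinct word remains, take a position where they do not all agree. Among the letters occurring there, take one that occurs in the fewest distinct words, and keep only those words. Their number at least halves. After at most $r$ positions one word is left, and the corresponding monomial has the required coefficient.
\end{proof}

Choose a random prime $p\in[n^{a+4},2n^{a+4}]$, and give all variables independent random values in $\mathbb F_p$. There are $O(r\sqrt n)$ variables. We compare field elements as integers in $\{0,\dots,p-1\}$.

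\paragraph*{Clusters.}
In the first labeling, the label of $(P,\sigma)$ is the value of $\Phi_r$ on its profile, with $r=O(\log n)$. In the second, it is the minimum over $e\in U$ of the value of $\Phi_r$ on the profile at $e$, with $r=O(1)$. In each case $r$ is large enough for Lemma~\ref{lem:halving} to apply to any two of the profiles used.

\paragraph*{Bundles.}
Let $P=\beta(S)$, and let $\tau$ be an enumeration of $S$. The \emph{code} of a petal is the lexicographically least description of an isomorphic copy of the petal with $\tau$ distinguished. It has $O(\log n)$ bits, so we may treat it as a letter. Let $\Psi(\tau)$ be the sum of $y_{1,0}(\alpha)$ over the codes $\alpha$ of all petals of $S$. This polynomial determines the multiset of codes, and hence the isomorphism type of $(P,\tau)$. In both labelings, the label of $(P,\sigma)$ is the least value of $\Psi(\tau)$ over all $\tau$ that begin with $\sigma$.

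\paragraph*{Faithfulness.}
These labelings are legal. Fix $H$ and $H'$. Say that a \emph{collision} occurs if two of their profiles with no common word, or two different polynomials $\Psi$, get the same value. There are $O(n^2)$ pairs to consider. For each pair, the difference is a polynomial of degree $O(n)$ with a nonzero coefficient of absolute value $2^{O(n)}$. This coefficient has $O(n)$ prime divisors, so $p$ divides it with probability $O(n^{-a-3}\log n)$. If $p$ does not divide it, the Schwartz--Zippel lemma bounds the probability of equal values by $O(n^{-a-3})$. So for large $n$ a collision has probability at most $n^{-a}$.

If there is no collision, then equal labels imply a common word or equal multisets of codes. Hence the labeling is faithful.

\subsection{Conclusion of the proof}

\paragraph*{The auxiliary structure.}
Store each edge with some fixed order of its vertices. Let $\B$ be the incidence structure of $H$, with incidences numbered by these orders. Call two edges, possibly equal, \emph{near} if their distance in $\Lambda$ is at most $(2g+2)t$. Add to $\B$ arcs between all near pairs. For each near pair and each choice of enumerations of the two edges, add a predicate that compares the two labels.

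One edge update changes $\B$ in $O(1)$ places, which are found by local search. Also, $\B$ has bounded treewidth. To see this, take a tree decomposition of the incidence graph. In every bag, replace each edge and each vertex of degree at most $2t$ by a large enough ball around it, in the incidence graph without the vertices of larger degree. These balls have bounded size.

Thin sets, petals, bundles, candidates, adjacency and gripping are $\MSO$-definable in $\B$, directly from the definitions. By Lemma~\ref{lem:pieces}(a), the union of the cluster of $A$ is the least superset of $A$ that contains, with each candidate, all adjacent candidates. So clusters and pieces are definable too.

\paragraph*{Evaluating $\Phi_r$.}
Mark an edge of $P$ and the vertices of $\sigma$ by unary predicates. A plan is encoded by $O(1)$ sets. Consecutive entries of a segment are near, so a listing is encoded by one directed path in $\B$ per segment, together with a coloring of each path that gives the enumerations. The order of the entries is definable from the paths.

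A formula can check that a path follows its run. It asks for cut points such that the first prefix is $X_0$, each further prefix arises from the previous one by the rule of the run, and the rule adds nothing to the whole path. The layers, the sets $Y$, and the letters apart from their labels are then definable.

Minimality is definable as well. In two listings of one plan, corresponding entries lie in the same layer of the same segment, at the same bounded offset. They are near, so their labels can be compared in $\B$. We get a formula $\varphi(\bar X)$ whose satisfying assignments correspond bijectively to the pairs of a plan and a minimal listing. We include in $\bar X$ sets that record the first entry of each segment and the letters apart from their labels.

Now $\Phi_r$ of the profile is a sum as in Lemma~\ref{lem:dp}, with $q=(r+2)^{O(1)}$. The value of $s$ on an edge stores, for each segment through it, a counter $l\le r$ and a bit telling whether the entry is read. Weights $0$ and $1$ enforce that the counter starts at $0$, grows by the bit along each arc of the path, and admits at most $r$ reads, and that unused values are zero. The weight of an entry is its $x$-variable, multiplied by its $y$-monomial if it is read.

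\begin{proof}[Proof of Lemma~\ref{lem:fingerprint}]
It remains to give the algorithms.

(a) Maintain $\B$ with Lemma~\ref{lem:dp}, on a pool of $O(n)$ elements. The label of a cluster piece is obtained by setting $O(1)$ marks and reading $Z$, in amortized time $\log^{O(1)}n$. For bundles, keep the nonzero values $\Psi(\tau)$ in a search tree. When an edge $e$ is inserted or deleted, a petal can appear or disappear only if, in one of the two versions, it is a patch that contains $e$ or has an inner vertex in $V(e)$. There are $O(1)$ such patches, and local search finds them.

The two versions are $(w^2,w+1)$-close. Store the larger one, and mark $e$ and the other edges outside $O_0$. The parts of both versions are now $\MSO$-definable, and so is the set $O^*$ from the proof of Lemma~\ref{lem:contraction}(c). By that proof, the outputs agree on $O^*$, and each version has $O(1)$ parts outside $O^*$.

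We list these parts by repeatedly asking for an edge outside $O^*$ that lies in no part found so far, and marking it. Their boundaries, and the sets $S$ of bundles, are listed in the same way. We compute their labels with the respective version stored. Then we output the old parts as deletions and the new parts as insertions. All this takes $O(1)$ operations of Lemma~\ref{lem:dp}.

(b) All patches can be listed in linear time. Thin sets matter only through their components that meet the set in question, so $\theta$ of a set of bounded size is computed in constant time. The same holds for the last condition in the definition of crowdedness. Group the petals by boundary with a hash table, and find the clusters by graph search. Each edge lies in $O(1)$ bundles, so the maximal ones are found by comparing sizes. This gives all pieces, and the labels of bundles, in expected linear time.

For a cluster, restrict $\B$ to the edges within distance $t$ of $U$ in $\Lambda$ and their vertices, and mark the vertices that have other incident edges. This structure has size $O(|U|)$ and suffices to define the context. Multiply each term of $Z$ by a new variable $\xi_e$, where $e$ is the root of the plan. As $q=O(1)$, Lemma~\ref{lem:dp} gives a circuit of size $O(|U|)$ for $Z$. The derivative $\partial Z/\partial\xi_e$ is $\Phi_r$ of the profile at $e$. By the theorem of Baur and Strassen~\cite{BS}, all partial derivatives of a circuit can be evaluated in time linear in its size. By Lemma~\ref{lem:triple}, the sizes $|U|$ sum to at most $2|E(H)|$.

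To lift an isomorphism, consider each matched pair of pieces with matched boundary enumerations. For bundles, take the enumerations $\tau,\tau'$ that attain the minima, and match the petals by their codes. For clusters, take the roots that attain the minima. For each of their $O(1)$ plans, compute a minimal listing in linear time by Lemma~\ref{lem:dp}. Two listings with equal words give the isomorphism. This succeeds unless there is a collision.

Finally, consider the deterministic claim. For each cluster and each $\sigma$, compute the least word of the profile, spending time $O(|U|)$ on each of the $O(|U|)$ plans. For each bundle, compute the least sorted list of codes over all $\tau$ that begin with $\sigma$. Sort these strings jointly for both hypergraphs, and use their ranks as labels. This labeling is legal and faithful on the pair, and isomorphisms are lifted as above. The total time is $O(m^2)$.
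\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMW} J. Alman, M. Mnich, V. Vassilevska Williams. Dynamic parameterized problems and algorithms. \emph{ACM Trans. Algorithms}, 2020.
\bibitem{AP} S. Arnborg, A. Proskurowski. Canonical representations of partial 2- and 3-trees. \emph{BIT}, 1992.
\bibitem{AJMR} V. Arvind, P. Joglekar, P. Mukhopadhyay, S. Raja. Randomized polynomial time identity testing for noncommutative circuits. STOC 2017.
\bibitem{BS} W. Baur, V. Strassen. The complexity of partial derivatives. \emph{Theor. Comput. Sci.}, 1983.
\bibitem{Bod90} H. L. Bodlaender. Polynomial algorithms for graph isomorphism and chromatic index on partial $k$-trees. \emph{J. Algorithms}, 1990.
\bibitem{Bod96} H. L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.}, 1996.
\bibitem{BH} H. L. Bodlaender, T. Hagerup. Parallel algorithms with optimal speedup for bounded treewidth. \emph{SIAM J. Comput.}, 1998.
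\bibitem{Chen} J. Chen et al. Efficient fully dynamic elimination forests with applications to detecting long paths and cycles. SODA 2021. arXiv:2006.00571.
\bibitem{CW} B. Clark, G. Whittle. Tangles, trees, and flowers. \emph{J. Combin. Theory Ser. B}, 2013.
\bibitem{CMR} B. Courcelle, J. A. Makowsky, U. Rotics. On the fixed parameter complexity of graph enumeration problems definable in monadic second-order logic. \emph{Discrete Appl. Math.}, 2001.
\bibitem{book} M. Cygan et al. \emph{Parameterized Algorithms}. Springer, 2015.
\bibitem{DKTVZ} S. Datta, A. Khan, F. Tschirbs, N. Vortmeier, T. Zeume. Dynamic planar graph isomorphism is in DynFO. LICS 2026. arXiv:2604.22365.
\bibitem{DKT} Z. Dvo\v{r}\'ak, M. Kupec, V. T\r{u}ma. A dynamic data structure for MSO properties in graphs with bounded tree-depth. ESA 2014.
\bibitem{EGIS} D. Eppstein, Z. Galil, G. F. Italiano, T. H. Spencer. Separator based sparsification I. \emph{J. Comput. Syst. Sci.}, 1996.
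\bibitem{Ete} K. Etessami. Dynamic tree isomorphism via first-order updates. PODS 1998.
\bibitem{GRST} G. Goranci, H. R\"acke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
\bibitem{GNSW} M. Grohe, D. Neuen, P. Schweitzer, D. Wiebking. An improved isomorphism test for bounded-tree-width graphs. \emph{ACM Trans. Algorithms}, 2020. arXiv:1803.06858.
\bibitem{HW} J. E. Hopcroft, J. K. Wong. Linear time algorithm for isomorphism of planar graphs. STOC 1974.
\bibitem{Kor} T. Korhonen. Dynamic treewidth in logarithmic time. FOCS 2025. arXiv:2504.02790.
\bibitem{KMNPS} T. Korhonen, K. Majewski, W. Nadara, Mi. Pilipczuk, M. Soko\l{}owski. Dynamic treewidth. FOCS 2023. arXiv:2304.01744.
\bibitem{LPPS} D. Lokshtanov, Ma. Pilipczuk, Mi. Pilipczuk, S. Saurabh. Fixed-parameter tractable canonization and isomorphism test for graphs of bounded treewidth. \emph{SIAM J. Comput.}, 2017. arXiv:1404.0818.
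\bibitem{MPS} K. Majewski, Mi. Pilipczuk, M. Soko\l{}owski. Maintaining $\CMSO$ properties on dynamic structures with bounded feedback vertex number. STACS 2023. arXiv:2107.06232.
\bibitem{MSU} K. Mehlhorn, R. Sundar, C. Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. \emph{Algorithmica}, 1997.
\bibitem{Vis} U. Vishkin. Deterministic sampling---a new technique for fast pattern matching. \emph{SIAM J. Comput.}, 1991.
\end{thebibliography}

\end{document}
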